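\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\bold}[1]{\medskip\noindent{\bf #1 }\nopagebreak}
\newcommand{\e}{\varepsilon}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Cor}{Cor}

\begin{document}
\title{Mixing flows on surfaces cannot be classified}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To every measure preserving flow we associate a smooth, area preserving, mixing flow on the torus with one fixed point, so that two of the smooth flows are isomorphic exactly when the original flows are. The same can be done, with more fixed points, on every closed surface that carries an ergodic flow. Thus the isomorphism problem is as hard for mixing flows on surfaces as it is in general.
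\end{abstract}

\maketitle

\section{Introduction}

\bold{Motivation and main result.} How complicated can the ergodic theory of a flow on a surface be? The orbits are simple. An ergodic area preserving flow with finitely many fixed points is a suspension flow over an interval exchange transformation. It has zero entropy, and any two such flows agree up to a measurable time change \cite{Kat77,ORW}.

Any complexity must therefore come from the speed at which orbits are traversed. Kochergin showed that slowing down near a degenerate fixed point can produce mixing \cite{Koc}. Chaika and Wright showed that non-degenerate saddles can do the same \cite{CW}, although typically they do not \cite{Ulc}. Such results settle one property at a time. Behind them is von Neumann's problem of classifying the flows up to isomorphism. We prove that, for this problem, nothing is gained by assuming that a flow is smooth, mixing and two dimensional.

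\begin{thm}\label{T:main}
Let $\Sigma$ be a closed connected surface with a smooth area, other than the sphere, the projective plane and the Klein bottle. There is a Borel map $T\mapsto\Psi^T$ from measure preserving flows on $[0,1]$ to smooth, area preserving, mixing flows on $\Sigma$, such that $\Psi^T$ and $\Psi^{T'}$ are isomorphic if and only if $T$ and $T'$ are isomorphic. The same holds if $T$ ranges over measure preserving transformations. On the torus, each $\Psi^T$ has exactly one fixed point.
\end{thm}

Smooth means $C^\infty$, and isomorphism is measure theoretic. Abstract systems carry the weak topology, and smooth flows the $C^\infty$ topology on vector fields. No ergodicity or entropy assumption is made on $T$. The three excluded surfaces have no ergodic area preserving flows at all; see \cite{Blo}.

\begin{cor}\label{C:main}
Isomorphism of smooth, area preserving, mixing flows on $\Sigma$ is Borel bireducible with isomorphism of all measure preserving flows. It is a complete analytic set, and so is not Borel. It is not classifiable by countable structures.
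\end{cor}

\bold{A skew product.} It is convenient to let $T$ be an action of a countable abelian group $\Gamma$ on $[0,1]$. We build one rank one flow $R$, on a space $X$, and one cocycle over it. The cocycle acts on infinite sequences of points of $[0,1]$, by permuting the terms and applying $T$ to all of them. The resulting skew product $\Phi^T$ depends on $T$ canonically.

\begin{thm}\label{T:skew}
Each $\Phi^T$ is mixing. The factor maps from $\Phi^T$ to $\Phi^{T'}$ are exactly the maps
$$(x,y_1,y_2,\ldots)\mapsto\Phi_s^{T'}(x,\psi y_1,\psi y_2,\ldots),$$
where $s\in\bR$ and $\psi$ is a factor map from $T$ to $T'$.
\end{thm}

\bold{Suspension flows.} The main difficulty is to fit $\Phi^T$ onto a surface.

\begin{thm}\label{T:model}
There is an irrational $\alpha$ such that each $\Phi^T$ is isomorphic to a suspension flow over the rotation by $\alpha$, which comes from a smooth area preserving flow on the torus with exactly one fixed point. The smooth flow is a Borel function of $T$.
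\end{thm}

All long orbit segments of a rotation look alike, so the information in $T$ has to be stored in delays. Our cocycle is chosen so that most long orbit segments of $\Phi^T$ consist of nearly the same blocks, in the same order, with different gaps in between. The law of large numbers makes this true at a rate that does not depend on $T$.

We realize each gap as a passage through a small box in which the flow is very slow. The delay must depend on the orbit in a complicated way. This is compatible with smoothness because each block repeats one pattern an enormous number of times, and more repetitions make the vector field in the boxes smaller without making it more complicated.

\bold{Open problems.} Our fixed points are infinitely degenerate, and the proof uses this. In particular, we prove nothing about the class of flows in \cite{CW}.

\begin{prob}
Is isomorphism Borel among ergodic area preserving flows on surfaces with only non-degenerate fixed points? Is it Borel among real analytic ones?
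\end{prob}

\bold{Some pointers to the literature.} For abstract ergodic transformations, isomorphism is not classifiable by countable structures \cite{Hjo,FW1} and is complete analytic \cite{FRW}. Foreman and Weiss proved the latter for diffeomorphisms of the two-torus \cite{FW2}, and Kunde for weakly mixing ones \cite{Kun}. Gerber and Kunde proved it for $K$-diffeomorphisms and zero entropy mixing diffeomorphisms in higher dimension \cite{GK1,GK2}. Suspending such examples gives flows in dimension at least three. We know of no earlier result of this kind for flows on surfaces. The complexity of isomorphism within one time change class is also raised in \cite{BIRS}.

Several ingredients are borrowed. The use of long repetitions to obtain smooth models functorially is due to Foreman and Weiss \cite{FW3}. Combining minimal self-joinings with permutations of coordinates goes back to Rudolph \cite{Rud}. Our skew product is a Rokhlin cocycle extension \cite{LL}, and its fibers resemble the split words of \cite{Smo}. Lemma \ref{L:word} is a version of the nesting arguments of \cite{Kat77,ORW}. Mixing comes from staircase spacers, as in \cite{Ada}; see \cite{Fay} for smooth rank one mixing in dimension three. The passage from the torus to other surfaces follows \cite{Blo,Kat79}.

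\bold{The organization of this paper.} Section \ref{S:back} contains two preliminary lemmas, and Section \ref{S:param} fixes the parameters. We define $\Phi^T$ in Section \ref{S:skew}, and prove Theorem \ref{T:skew} in Sections \ref{S:mix} and \ref{S:factor}. Section \ref{S:surgery} describes two local surgeries, which are used in Section \ref{S:model} to prove Theorem \ref{T:model}. Section \ref{S:surface} completes the proof of Theorem \ref{T:main}.

\bold{Constants.} Unless something else is said, $C$ and the constants in $O(\cdot)$ are absolute. Distances between probability vectors are in total variation.

\section{Words and rotations}\label{S:back}

\begin{lem}\label{L:word}
Let $\cA$ be a finite alphabet and $\e>0$. There is a word $a_1\cdots a_L$ in which all letters occur equally often, and a word $a'_1\cdots a'_{L'}$ with $L'\geq(1-\e)L$, which is a subsequence of $\pi(a_1)\cdots\pi(a_L)$ for every permutation $\pi$ of $\cA$.
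\end{lem}

\begin{proof}
For words of equal length, let $\bar f$ be the proportion of letters left out of a longest common subsequence. Let $\pi_1,\ldots,\pi_m$ be the permutations of $\cA$, and set $D(u)=\max_{i,j}\bar f(\pi_iu,\pi_ju)$. Put $u^+=(\pi_1u\cdots\pi_mu)^r$. All letters occur equally often in $u^+$.

Any two words $\pi u^+$ and $\pi'u^+$ consist of $rm$ blocks of the form $\pi_iu$. After a shift by fewer than $m$ blocks, at least $r$ pairs of opposite blocks are identical. Hence
$$D(u^+)\leq 1/r+(1-1/m)D(u).$$
Taking $r$ large and iterating, we get a word $a$ with $D(a)\leq\e/m$. For each $\pi$, deleting at most $\e L/m$ letters from $a$ leaves a subsequence of $\pi a$. Make all these deletions.
\end{proof}

\bold{Rotations.} Given integers $k_n\geq3$, define $\omega_0=1$ and $\omega_n/\omega_{n+1}=k_n-1/(k_{n+1}-\cdots)$. Then
$$\omega_{n+2}=k_n\omega_{n+1}-\omega_n,\qquad k_n-1<\omega_n/\omega_{n+1}<k_n.$$
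The number $\alpha=\omega_1$ is irrational, since the $\omega_n\in\bZ+\alpha\bZ$ are positive and tend to zero. Let $[0,1)=I_0\supset I_1\supset\cdots$ be half open intervals with $|I_n|=\omega_n$. A \emph{pass of level $n$} is an orbit segment of the rotation by $\alpha$ from a point of $I_n$ to its first return to $I_n$.

\begin{lem}\label{L:rot}
The first return map to $I_n$ is $q\mapsto q+\omega_{n+1}$ modulo $\omega_n$. Off the rightmost subinterval of length $\omega_{n+1}$, the number of steps in a pass is constant and at most $2/\omega_n$. The visits of a pass of level $n+1$ to $I_n$ are $\omega_{n+1}/2$ separated.
\end{lem}

\begin{proof}
The first and last statements follow by induction from the recursion, since $\omega_{n+2}<\omega_{n+1}/2$. The number of steps is determined by the displacement, because $\alpha$ is irrational. The bound holds because the images of an interval before its first return are disjoint.
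\end{proof}

\section{Picking the parameters}\label{S:param}

Fix a countable abelian group $\Gamma$, and a sequence $e_0,e_1,\ldots$ in which every element of $\Gamma$ occurs infinitely often. Let $\bY=[0,1]^{\mathbb N}$ with the product measure. Let $\cG=\Sym(\infty)\times\Gamma$, where $\Sym(\infty)$ is the group of finitely supported permutations. An action $T$ of $\Gamma$ gives an action of $\cG$ on $\bY$,
$$((\sigma,e)y)_i=T_ey_{\sigma^{-1}(i)}.$$

\bold{Types.} We will choose integers $1=d_0<d_1<\cdots$. Let $E_n$ be the set of sums $\sum_{j\in J}e_j$ with $J\subset\{0,\ldots,n-1\}$. The \emph{$n$-type} of $y\in\bY$ records which dyadic interval of length $2^{-n}$ contains $T_ey_i$, for all $e\in E_n$ and $i\leq d_n$. It lies in a finite set $\cK_n$ that does not depend on $T$. Let $\nu_n$ be its distribution, which does.

The \emph{letters} at stage $n$ are the elements of
$$\cA_n=\Sym(d_{n+1})\times\{0,e_n\}\subset\cG.$$
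If $a\in\cA_n$, the $(n+1)$-type $\tau$ of $y$ determines the $n$-type of $ay$, which we denote $a\cdot\tau$. Call $\tau$ \emph{typical} if, for $a$ uniform in $\cA_n$, the distribution of $a\cdot\tau$ is within $\e_n$ of $\nu_n$.

\bold{Assumptions.}
\begin{enumerate}
\item For every $T$, the typical types have $\nu_{n+1}$ measure at least $1-\e_n$.
\item Words $a_1\cdots a_{L_n}$ and $a'_1\cdots a'_{L'_n}$ are given by Lemma \ref{L:word} for $\cA_n$ and $\e_n$.
\item $M_n=1+\lfloor n/\e_n\rfloor$, $A_n=\e_nM_n$, $B_n=L_nM_n$ and $B'_n=L'_nM_n$. Numbers $\vartheta_b\in(\e_n/8,\e_n/4)$, for $0\leq b<B_n$, are such that the differences $(b'+\vartheta_{b'})-(b+\vartheta_b)$, $b\neq b'$, are all distinct.
\item $\e_0=10^{-4}$, $\e_{n+1}\leq\e_n/8$ and $\e_{n+1}\leq1/(1+B_0+\cdots+B_n)$. Moreover $\e_{n+1}$ is sufficiently small in terms of $n,\e_n,B_n$. We set $\zeta_n=\e_{n+1}^3$.
\item $h_0=300$, $S_n=(1+\e_n)N_nh_n$ and $h_{n+1}=B_nS_n$. The integer $N_n$ is sufficiently large in terms of all the parameters in (1)--(4) and $N_0,\ldots,N_{n-1}$. In particular $A_n\leq\e_nh_n/4$ for all $n$.
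\end{enumerate}

\begin{rem}
None of the parameters depends on $T$. Those in (1)--(4) are chosen first, for all $n$. The smallness in (4) is needed only in Section \ref{S:model}. A \emph{stage $n$ constant} is one that may depend on (1)--(4) and on $N_0,\ldots,N_{n-1}$, but not on $T$ or on $N_n,N_{n+1},\ldots$. Every requirement on $N_n$ below is that it exceed a stage $n$ constant, and there are finitely many for each $n$.
\end{rem}

Only (1) needs justification. For $e\in\{0,e_n\}$ and $\sigma$ uniform, $(\sigma,e)\cdot\tau$ is a sample of size $d_n$, without replacement, from $d_{n+1}$ symbols. Under $\nu_{n+1}$ these symbols are independent, with the same distribution as the $d_n$ symbols of an $n$-type. They lie in an alphabet that does not depend on $T$ or $d_{n+1}$. So Chebyshev's inequality gives (1) for $d_{n+1}$ large, uniformly in $T$.

\begin{prop}\label{P:master}
For each $T$ and $n$ there is a \emph{master word} $\tau^*_1\cdots\tau^*_{L'_n}$ in the alphabet $\cK_n$, and for each $\tau\in\cK_{n+1}$ an increasing map $\iota_\tau:\{1,\ldots,L'_n\}\to\{1,\ldots,L_n\}$, with the following properties.
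\begin{enumerate}
\item The empirical distribution of the master word is within $3\e_n$ of $\nu_n$.
\item If $\tau$ is typical, $\tau^*_p=a_{\iota_\tau(p)}\cdot\tau$ for all but $2\e_nL_n$ values of $p$.
\end{enumerate}
These objects can be chosen as Borel functions of $T$.
\end{prop}

\begin{proof}
Fix a typical $\tau^\circ$ and put $\tau^*_p=a'_p\cdot\tau^\circ$. This gives (1). If $\tau$ is typical, the distributions of $a\cdot\tau$ and $a\cdot\tau^\circ$ are within $2\e_n$. So there is a permutation $\pi$ of $\cA_n$ with $a\cdot\tau=\pi(a)\cdot\tau^\circ$ for all but a proportion $2\e_n$ of letters. Choose $\iota_\tau$ with $a'_p=\pi(a_{\iota_\tau(p)})$. This gives (2). For other $\tau$, use the identity for $\pi$. Finally, $\nu_n$ is continuous in $T$, and we may always make the first valid choice in a fixed finite list.
\end{proof}

\section{A skew product over a rank one flow}\label{S:skew}

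\bold{The base.} We construct towers $X_0\subset X_1\subset\cdots$ of heights $h_n$. Cut $X_n$ into $B_nN_n$ \emph{copies} of equal width. Put these into a tower $X_{n+1}$ of height $h_{n+1}$ as follows, and fill the remaining heights with spacer.

The copies are grouped into $B_n$ \emph{blocks} of $N_n$ copies. Block number $b=(p-1)M_n+i$, where $1\leq p\leq L_n$ and $0\leq i<M_n$, has \emph{letter} $a_p$ and \emph{label} $i$. It starts at height $s_b=(b+\vartheta_b)S_n$. With
$$t_n(\theta)=h_n\theta+\frac{\e_n\theta^2}{2N_n},$$
its $j$-th copy, $0\leq j<N_n$, starts at height $s_b+t_n(iN_n+j)-t_n(iN_n)$. So the $j$-th copy and the spacer that follows it have total length
\begin{equation}\label{E:period}
h_n+\e_n\Big(i+\frac{j+1/2}{N_n}\Big),
\end{equation}
and the block has length $\ell_i=N_n(h_n+\e_n(i+1/2))$. By Assumption 5, block $b$ lies in $[bS_n,(b+1)S_n]$, at distance at least $\e_nS_n/8$ from both ends.

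We get a rank one flow $R$ on a probability space $(X,\mu)$, with $\mu(X_n)\geq1-2\e_n$. Let $v_n(x)$ be the height of $x$ in $X_n$.

\bold{The cocycle.} Define $\gamma_n:X_n\to\cG$ by $\gamma_0=1$, by $\gamma_{n+1}=\gamma_na$ on a copy whose block has letter $a$, and by $\gamma_{n+1}=1$ on the new spacer. Then $\gamma_n$ is a function of $v_n$ with values in $\Sym(d_n)\times E_n$. Put
$$c(x,t)=\gamma_n(R_tx)\gamma_n(x)^{-1},\qquad \Phi^T_t(x,y)=(R_tx,c(x,t)y),$$
where $n$ is any index with $0\leq v_n(x)+t<h_n$. The choice of $n$ does not matter.

On $X_n\times\bY$ put $z_n=\gamma_n(x)^{-1}y$, and let $\tau_n$ be the $n$-type of $z_n$. These are constant as we flow up the tower, and are independent of $v_n$. On a copy with letter $a$ we have $z_n=az_{n+1}$. Hence
$$(\tau_n,v_n)=\Pi_n(\tau_{n+1},v_{n+1}),$$
where $\Pi_n$ subtracts the starting height of the copy and replaces $\tau$ by $a\cdot\tau$.

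The heights determine $x$. Given $x$, the type $\tau_n$ determines $y_1,\ldots,y_{d_n}$ to within $2^{-n}$. So we may identify $X\times\bY$, modulo null sets, with the space of sequences $(\tau_n,v_n)$, defined for large $n$ and compatible with the $\Pi_n$. The flow adds $t$ to $v_n$ for all large $n$.

A \emph{test function} is a function of $(\tau_m,v_m)$, for some $m$, which is Lipschitz in $v_m$ and vanishes at both ends of $X_m$ and outside $X_m$. For $n\geq m$ it is also a function of $(\tau_n,v_n)$ with the same Lipschitz constant. Test functions are dense in $L^2$.

\bold{Exchanging copies.} Suppose $V_n:X\to X$ is the identity off $X_n$, and permutes the copies of $X_n$ in $X_{n+1}$ by a permutation that may depend on $\gamma_n(x)$. Then $V_n$ preserves $\mu$ and $v_n$. It moves each point along its orbit, by one of finitely many times. Since the heights generate,
\begin{equation}\label{E:V}
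\theta\circ V_n\to\theta\quad\text{in measure}
\end{equation}
for every measurable map $\theta$ from $X$ to a separable metric space. If $V_n$ moves $x$ from letter $a$ to letter $\tilde a$, the value of the cocycle is $\gamma_n(x)\tilde aa^{-1}\gamma_n(x)^{-1}$.

\begin{lem}\label{L:equiv}
Let $\cG$ act by homeomorphisms on a separable metric space. Let $\theta$ be a measurable map from $X$ to this space with $\theta(R_tx)=c(x,t)\theta(x)$ almost everywhere, for each $t$. Then $\theta$ is almost everywhere equal to one fixed point of $\cG$.
\end{lem}

\begin{proof}
Let $\sigma\in\Sym(\infty)$. For large $n$, the map $a\mapsto\gamma_n(x)^{-1}\sigma\gamma_n(x)a$ permutes $\cA_n$. All letters have equally many copies, so there is $V_n$ that changes letters in this way. On $X_n$ we have $\theta\circ V_n=\sigma\theta$. By \eqref{E:V}, $\sigma\theta=\theta$.

Let $0\neq e\in\Gamma$. For $n$ with $e_n=e$, let $V_n$ exchange the letters $(\sigma,0)$ and $(\sigma,e)$, for all $\sigma$. At each point of $X_n$ the cocycle is $e$ or its inverse, so \eqref{E:V} shows that $e$ fixes $\theta(x)$.

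Thus $\theta$ takes values in the fixed points. It is therefore invariant under the ergodic flow $R$.
\end{proof}

If $F$ is a $\Phi^T$ invariant function, apply the lemma to $x\mapsto F(x,\cdot)\in L^2(\bY)$. By the Hewitt--Savage zero-one law, $F$ is constant. So $\Phi^T$ is ergodic.

\section{Mixing of the skew product}\label{S:mix}

In this section we drop the index $n$ from $h,\e,M,A,B,N$. For $F$ supported in $[0,h]$, write $\tilde F(u)=\sum_{j=0}^{MN-1}F(u-t_n(j))$.

\begin{lem}\label{L:chirp}
There is a stage $n$ constant $K\geq h$ such that the following holds for $N$ large. Let $F,F'$ be $1$-Lipschitz, bounded by $1$ and supported in $[0,h]$. If $|r|\geq K$ and the intervals $J$ and $J+r$ lie in $[0,t_n(MN)]$, then
$$\Big|\int_J\tilde F(u)\tilde F'(u+r)\,du\Big|\leq|J|\,\Big|\frac1h\int F'\Big|+\e N.$$
\end{lem}

\begin{proof}
Implied constants in this proof depend on $h,\e,M$. Let $\theta(u)$ be the inverse of $t_n$, and let
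$$P(u)=1/\theta'(u)=\sqrt{h^2+2\e u/N}\in[h,h+A].$$
Then $\tilde F(u)=F(P(u)\{\theta(u)\})+O(1/N)$, where braces denote the fractional part. The function $F(P\{\theta\})$ is Lipschitz on $[h,h+A]\times\bR/\bZ$. Replace it, and the same function for $F'$, by a Fej\'er mean in $\theta$. Since $|J|=O(N)$, a bounded degree suffices to change the integral by at most $\e N/2$.

The product of the constant terms contributes at most $|J||h^{-1}\int F'|$. The other coefficients have bounded variation in $u$. After integration by parts, it suffices to show that on every subinterval of $J$,
$$\int e^{2\pi i\phi}=O(N/\sqrt K+\sqrt K),\qquad\phi(u)=k\theta(u)+k'\theta(u+r),$$
for bounded integers $(k,k')\neq(0,0)$. We then choose $K$ large, and then $N$.

Write $\hat P(u)=P(u+r)$, so that $\phi'=k/P+k'/\hat P$ and $\hat P^2-P^2=2\e r/N$. The ratio $\hat P/P$ is monotone, so $\phi''$ changes sign at most once. By the first derivative test, the set where $|\phi'|\geq\sqrt K/N$ contributes $O(N/\sqrt K)$. On its complement,
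$$(k^2-k'^2)P^2+2\e k^2r/N=k^2\hat P^2-k'^2P^2=O(\sqrt K/N).$$
If $k^2\neq k'^2$, the left side is affine in $u$ with slope at least $2\e/N$ in absolute value, so the complement has length $O(\sqrt K)$. If $k^2=k'^2$, the left side is at least $2\e K/N$ in absolute value, so the complement is empty for large $K$.
\end{proof}

\begin{prop}\label{P:mix}
$\Phi^T$ is mixing. In particular, so is $R$.
\end{prop}

\begin{proof}
Let $F,F'$ be test functions of level $m$, bounded by $1$ and $1$-Lipschitz in the height, with $\int F'=0$. For $n\geq m$ and $t>0$, let $\Cor_n(t)$ be the integral of $F\cdot F'\circ\Phi^T_t$ over the points that flow, without leaving $X_{n+1}$, from one copy of $X_n$ to a different copy. For $t>h_m$ the full integral is $\sum_{n\geq m}\Cor_n(t)$. We have $\Cor_n(t)=0$ for $t\geq h_{n+1}$, and $|\Cor_n(t)|\leq t/h_n$. So for large $t$ all but two terms have a small sum, and it suffices to prove
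$$\sup_{t>0}|\Cor_n(t)|\to0.$$

Write $F_z(v)$ for the value of $F$ at $z_n=z$ and $v_n=v$, extended by zero to $v\in\bR$. Fix $\delta>0$. By the mean ergodic theorem there is $\ell$ such that for all large $n$,
$$\frac1h\iint\Big|\frac1\ell\int_0^\ell F'_z(v+s)\,ds\Big|^2dv\,dz\leq\delta^2.$$
Put $\cC(r)=h^{-1}\iint F_z(v)F'_z(v+r)\,dv\,dz$. This function is $1$-Lipschitz, bounded by $1$ and supported in $[-h,h]$. Cauchy--Schwarz gives, for every interval $J$,
\begin{equation}\label{E:avg}
\Big|\int_J\cC\Big|\leq\delta|J|+\ell,\qquad\int\Big|\frac1h\int F'_z\Big|\,dz\leq2\delta.
\end{equation}

\bold{Case 1: $t\leq K$.} For $N$ large, the two copies lie in the same block. Copies $j$ and $j+k$ of a block with label $i$ start at distance $k(h+\e(i+j/N))+O(k^2/N)$, and only $k=O(K)$ contribute. Up to an error that is at most $\e$ for $N$ large, $|\Cor_n(t)|$ is therefore bounded by the absolute value of
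$$\sum_{k\geq1}\frac1A\int_0^A\cC(t-k(h+s))\,ds=\sum_{k\geq1}\frac1{kA}\int_{J_k}\cC,$$
where $J_k=[t-k(h+A),t-kh]\cap[-h,h]$. For each $s$, at most three $k$ satisfy $|t-k(h+s)|\leq h$. Hence $\sum|J_k|/(kA)\leq3$, and all but six of the $J_k$ are empty or equal to $[-h,h]$. By \eqref{E:avg}, the sum is at most $6\delta+6\ell/A$ once $\ell\leq\delta h$. Recall that $A\to\infty$.

\bold{Case 2: $t>K$.} A pair of blocks $b,b'$, with letters $a,\tilde a$ and labels $i,i'$, contributes at most
$$\frac1{BNh}\int\Big|\int_J\tilde F_{az}(u)\tilde F'_{\tilde az}(u+r)\,du\Big|\,dz.$$
Here $r=t+s_b-t_n(iN)-s_{b'}+t_n(i'N)$, and $J$ is the set of $u$ in $[t_n(iN),t_n(iN+N)]$ with $u+r$ in $[t_n(i'N),t_n(i'N+N)]$. At most $2B$ pairs have $J$ nonempty, and the lengths of these intervals sum to at most $2BNh$.

By Lemma \ref{L:chirp} and \eqref{E:avg}, the pairs with $|r|\geq K$ contribute at most $4\delta+2\e$. If $|r|<K$ and $i\neq i'$ then $|J|\leq K$, so such pairs contribute at most $2K/N$. If $|r|<K$ and $i=i'$, then $b\neq b'$ and $s_{b'}-s_b$ is within $K$ of $t$. By Assumption 3, for $N$ large this holds for at most one pair, which contributes at most $2/B$.

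Thus $\limsup_n\sup_t|\Cor_n(t)|\leq6\delta$.
\end{proof}

\section{Factor maps}\label{S:factor}

We use Ryzhikov's theorem that mixing rank one flows have minimal self-joinings \cite{Ryz}. That is, every ergodic self-joining of $R$ is either $\mu\times\mu$ or is carried by the graph of some $R_s$.

\begin{proof}[Proof of Theorem \ref{T:skew}]
Mixing is Proposition \ref{P:mix}, and the maps in the statement are clearly factor maps. Let $\Theta$ be any factor map from $\Phi^T$ to $\Phi^{T'}$, and let $\pi(x,y)\in X$ be its first coordinate. The distribution of $(x,\pi(x,y))$ is an ergodic self-joining of $R$.

Suppose it is the product. Then $\pi(x,\cdot)$ has distribution $\mu$ for almost every $x$. Fix $E\subset X$ of measure $1/2$, and put $\theta(x)=1_E\circ\pi(x,\cdot)\in L^2(\bY)$. Let $V_n$ cyclically permute the copies in each block. On $X_n$ we have $V_nx=R_rx$ with $|r|\geq h_n$ and $c(x,r)=1$. Thus $\pi(V_nx,y)=R_r\pi(x,y)$, and
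$$\|\theta(V_nx)-\theta(x)\|^2=\mu(E\triangle R_{-r}E).$$
This tends to $1/2$ because $R$ is mixing, contradicting \eqref{E:V}.

So, after composing with some $\Phi^{T'}_{-s}$, we have $\Theta(x,y)=(x,\theta_x(y))$. Each $\theta_x$ preserves the measure on $\bY$, and $\theta_{R_tx}=c(x,t)\theta_xc(x,t)^{-1}$, where $\cG$ acts through $T'$ on the left and through $T$ on the right. Apply Lemma \ref{L:equiv} to the space of measure preserving maps of $\bY$, with convergence in measure. We find that $\theta_x=\theta$ is constant and intertwines the two actions of $\cG$.

The first coordinate of $\theta(y)$ is invariant under the permutations that fix $1$. By the Hewitt--Savage law it has the form $\psi(y_1)$. Using transpositions, the $i$-th coordinate is $\psi(y_i)$. Using $\Gamma$, the map $\psi$ intertwines $T$ and $T'$.
\end{proof}

Note that $\Theta$ is invertible exactly when $\psi$ is.

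\section{Two surgeries in a flow box}\label{S:surgery}

Given functions $H$ and $\rho>0$ of $(x,y)$, the vector field $\rho^{-1}(H_y,-H_x)$ preserves $H$ and the area $\rho\,dx\,dy$. Where $H_y>0$, the time taken to cross a rectangle along the level $H=q$ is $\int\rho/H_y\,dx$, and the area form is $dq\,dt$.

A \emph{box} is a coordinate rectangle on which $\rho=1$ and $H$ is an increasing affine function of $y$ alone. The range of $H$ is its \emph{flux interval}. Rescaling $x,y,H$ gives the \emph{standard box} $[0,1]^2$ with $H=y$. Crossing times in the original box are those in the standard box, multiplied by the area and divided by the length of the flux interval.

The first surgery creates very slow boxes inside a given one.

\begin{lem}\label{L:open}
Fix $0<\zeta<1/100$, $m_*>0$ and an integer $s$. Let $G_1,\ldots,G_s\subset[0,1]$ be intervals of length $w$, at distance at least $\zeta/5$ from each other and from $0,1$, and let $G$ be their union. Let $m_i\geq m_*$ with $\sum m_i\leq1/4$.

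For small $w$ there is a smooth $H$ on $[0,1]^2$, with $H_y>0$, which agrees with $y$ to infinite order along the boundary. It has disjoint boxes of width $1/2$, areas $m_i$ and flux intervals $G_i$, at distance at least $\zeta/10$ from the boundary. Let $\varphi(q)$ be the crossing time, and $\varphi^\circ(q)$ the part of it spent outside these boxes.
\begin{enumerate}
\item For all $l\geq0$ and $\sigma>0$, with constants depending only on $l,\sigma,\zeta,m_*,s$,
$$\|H\|_{C^l}\leq C_l,\qquad|\varphi^{(l)}(q)|\leq C_{l,\sigma}(w+d(q,G))^{-1-l-\sigma}.$$
\item If $d(q,G)\geq\zeta/10$, then $\varphi(q)\leq262$.
\item Let $Z$ be a union of at most $s$ intervals, and let $q_j\in Z$ be $w/2$ separated. Then $w\sum\varphi^\circ(q_j)\leq Cs$. If no $q_j$ is within $\delta w$ of an endpoint of a $G_i$, then
$$w\sum\varphi^\circ(q_j)\leq C(|Z|+s\zeta)+o(1),$$
uniformly as $w\to0$ with $\delta,\zeta,m_*,s$ fixed.
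\end{enumerate}
\end{lem}

\begin{proof}
Choose intervals $Y_i\subset[0,1]$ of length $2m_i$, in the same order as the $G_i$, whose complementary intervals have lengths proportional to those of $G$. These lengths are at least $\zeta/10$. We define a diffeomorphism $U$ of $[0,1]$ that maps $Y_i$ affinely onto $G_i$.

Let $\chi(t)=e^{-1/t}/(e^{-1/t}+e^{-1/(1-t)})$, and note that $|\chi^{(l)}|\leq C_{l,\sigma}\chi^{1-\sigma}$. On a complementary interval let $U'$ be a constant $c$, except at distance $t<\zeta/100$ from an end, where
$$U'=c_0+(c-c_0)\chi(100t/\zeta).$$
Here $c_0=w/(2m_i)$ next to $Y_i$, and $c_0=1$ at $0$ and $1$. Choose $c$ to give the image the correct length. For small $w$ we have $1/2\leq c\leq3$. Then
$$|U^{(l+1)}|\leq C_{l,\sigma}(U')^{1-\sigma}\quad(l\geq1),\qquad w+d(U,G)\leq4U'\leq12.$$
For the second inequality, note that $U'$ is monotone on the transition next to $Y_i$, so $d(U,G)\leq U'$ there.

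Let $0\leq\beta\leq1$ equal $1$ on $[1/4,3/4]$ and vanish at distance at least $\zeta$ from this interval. Put
$$H=(1-\beta(x))y+\beta(x)U(y).$$
The boxes are $[1/4,3/4]\times Y_i$. Since $H_y\geq U'/3$ and $H_y\geq1-\beta\geq|H-U|$, we have
\begin{equation}\label{E:Hy}
w+d(H,G)\leq13H_y.
\end{equation}

Also $|\partial_y^lH_y|\leq C_{l,\sigma}H_y^{1-\sigma}$. For fixed $x$ we have $\partial_q=H_y^{-1}\partial_y$, so $|\partial_q^l(1/H_y)|\leq C_{l,\sigma}H_y^{-1-l-l\sigma}$. With \eqref{E:Hy}, this proves (1).

For (2), we have $1/H_y\leq130/\zeta$ on the two strips where $\beta$ varies, which have total width $2\zeta$. Elsewhere $1/H_y\leq2$ on the levels in question.

For (3), fix $x$. The function $1/H_y$ of $q$ has integral $1$ and $O(s)$ intervals of monotonicity. On each of them,
$$w\sum_j1/H_y(q_j)\leq2\int1/H_y\,dq+\max_jw/H_y(q_j).$$
By \eqref{E:Hy} the last term is at most $13$. This gives the first bound, and shows that the two strips contribute $O(s\zeta)$. The region where $\beta=0$ contributes $O(|Z|+sw)$.

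For $x\in[1/4,3/4]$, only the $q_j\notin G$ count, and the integral is $|U^{-1}(Z\setminus G)|\leq2|Z|+s\zeta$. At such a $q_j$, either $U'\geq1/2$, or $y$ lies in a transition at distance $t$ from some $Y_i$. In the latter case $\delta w\leq tU'$, so
$$\frac w{U'}\leq\min\Big(\frac t\delta,\frac{4w}{\chi(100t/\zeta)}\Big).$$
This tends to zero with $w$, uniformly in $t$.
\end{proof}

The second surgery prescribes the crossing time. Fix a smooth $\beta_0$, with $0\leq\beta_0\leq3$ and integral $1$, supported in $[1/4,3/4]$.

\begin{lem}\label{L:retime}
Let $0<\zeta<1/100$. Let $g\geq0$ be smooth and supported in $[\zeta/2,1-\zeta/2]$, with $|\int g-1|\leq1/100$. There are smooth $H,\rho$ on $[0,1]^2$, equal to $y$ and $1$ near the boundary, with $H_y>0$, whose crossing time equals $g+\zeta$ on $[\zeta/2,1-\zeta/2]$ and is at most $g+1$ everywhere. Moreover
$$\rho=1+\eta\beta_0(x)\beta_0(y),\quad|\eta|\leq\Big|\int g-1\Big|+2\zeta,\quad\|H\|_{C^l}\leq C_{l,\zeta}(1+\|g\|_{C^l})^{C_l}.$$
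\end{lem}

\begin{proof}
Choose $\beta,\chi\in C_c^\infty(0,1)$ as follows. We require $0\leq\beta\leq1-\zeta/2$, $\int\beta=1-\zeta$ and $\beta\geq1/2$ on $[1/4,3/4]$. We require $0\leq\chi\leq1$ and $\chi=1$ on $[\zeta/2,1-\zeta/2]$. Put $\eta=\int g-(1-\zeta)\int\chi$ and
$$D(x,q)=1-\beta(x)\chi(q)+\Big(\beta(x)\int\chi+\eta\beta_0(x)\Big)\frac{g(q)}{\int g}.$$
Then $D\geq\zeta/2$, $\rho\geq1/2$, and $\int_0^1D\,dq=\int_0^1\rho\,dy$ for each $x$. Define $H$ by
$$\int_0^{H(x,y)}D(x,q)\,dq=\int_0^y\rho(x,y')\,dy'.$$
Then $\rho/H_y=D(x,H)$, so the crossing time is $\int D\,dx=1-(1-\zeta)\chi+g$. Implicit differentiation gives the bound on $H$.
\end{proof}

\section{A smooth model on the torus}\label{S:model}

\bold{The layout.} Put
$$\lambda_n=\frac{1-(B'_n+1)\zeta_n}{B'_n}\leq\frac12,\qquad k_n=\Big\lceil\frac{N_n+1}{\lambda_n}\Big\rceil+1,$$
and take $\omega_n$ and $\alpha$ as in Section \ref{S:back}. With $w_n=\omega_{n+1}/\omega_n$,
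\begin{equation}\label{E:w}
N_n+1\leq\lambda_n/w_n\leq N_n+2.
\end{equation}
For $N_n$ large, $\omega_{n+1}h_{n+1}/(\omega_nh_n)=(1+\e_n)B_nN_nw_n$ lies in $[1,1+3\e_n]$. Hence
\begin{equation}\label{E:mass}
300\leq\omega_nh_n\leq600.
\end{equation}

Rescale $I_n$ to $[0,1)$. Divide it into \emph{buffers} $Z_0,\ldots,Z_{B'_n}$ of length $\zeta_n$, alternating with $B'_n$ \emph{cells} of length $\lambda_n$. An \emph{enlarged cell} is the $\zeta_n/10$ neighborhood of a cell. Let $I_{n+1}\subset Z_0$ start at $\zeta_n/4$. The \emph{gate} $G_k$ is the translate of $I_{n+1}$, by a multiple of its length, that contains the midpoint of $Z_k$.

Cell number $(p-1)M_n+i+1$ has \emph{label} $i$ and \emph{type} $\tau^*_p$. For $\tau\in\cK_{n+1}$, we extend $\iota_\tau$ to send this cell to block $(\iota_\tau(p)-1)M_n+i$, which has the same label.

A pass of level $n+1$ from $q$ consists of passes of level $n$, starting at $q,q+\omega_{n+1},\ldots$ modulo $\omega_n$. It meets each gate once, at the relative position that $q$ has in $I_{n+1}$. For a cell $c$, let $j_c$ be the least $j\geq0$ with $I_{n+1}+j\omega_{n+1}$ inside $c$. The passes numbered $j_c,\ldots,j_c+N_n-1$ form \emph{run $c$}. By \eqref{E:w} they all start in $c$, and at most three other passes do. Moreover, pass $j_c+j$ starts at a relative position $u_j\in[0,1]$ in $c$ with
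\begin{equation}\label{E:u}
|u_j-(j+1/2)/N_n|\leq3/N_n.
\end{equation}
The starting points of the runs divide the pass into \emph{stretches} $0,\ldots,B'_n$. Stretch $k$ meets $G_k$ and no other gate.

We want run $c$ to imitate block $\iota_\tau(c)$. Let $\Delta_0(\tau),\ldots,\Delta_{B'_n}(\tau)$ be the lengths of the intervals left in $[0,h_{n+1}]$ when these blocks are removed. Then
\begin{equation}\label{E:gap}
\Delta_k\geq\frac{\e_nh_{n+1}}{8B_n},\qquad\sum_k\Delta_k\leq2\e_nh_{n+1}.
\end{equation}
Let $m_k$ be the average of $\omega_{n+1}\Delta_k(\tau)$, as $\tau$ runs over the types of the cells of $I_{n+1}$. Put $\kappa_n=\e_n/\e_0$. By \eqref{E:mass} and \eqref{E:gap},
$$m_k\geq\e_n/B_n,\qquad\kappa_{n+1}+\sum_km_k\leq\kappa_n/4.$$

So if $Q_n$ is a box with flux interval $I_n$ and area $\kappa_n$, Lemma \ref{L:open} applies to it, with $\zeta=\zeta_n$ and $w=w_n$. It produces a box $Q_{n+1}$ with flux interval $I_{n+1}$ and area $\kappa_{n+1}$, and \emph{reservoirs} with flux intervals $G_k$ and areas $m_k$. We call this \emph{opening} $Q_n$.

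\bold{The vector field.} We work on the torus obtained from $[0,2]\times\bR/\bZ$ by gluing $(2,y)$ to $(0,y+\alpha)$. Start with $H=y$, $\rho=1$ and $Q_0=[0,1]^2$. The return map to the circle $x=0$ is the rotation by $\alpha$, and our surgeries do not change it. We use the word pass also for the corresponding orbit segment of the flow.

\begin{prop}\label{P:model}
There are smooth $H,\rho$, depending on $T$ in a Borel way, whose vector field vanishes at exactly one point and has the following properties.
\begin{enumerate}
\item A pass of level $n$ that starts in a cell with label $i$, at relative position $u$, lasts $h_n+\e_n(i+u)$.
\item In a pass of level $n+1$ that starts in a cell of type $\tau$, run $c$ starts at time $s_{\iota_\tau(c)}$.
\item Every pass of level $n$ spends time at most $CB_{n-1}/\omega_n$ outside $Q_n$. Here $B_{-1}=1$.
\item $\rho\geq1/2$, and each $\|\rho\|_{C^l}$ is bounded independently of $T$ and the $N_n$. Given $\delta_n>0$ depending only on Assumptions 1--4, we have $\|dH\|_{C^n(Q_n)}\leq\delta_n$ for $n\geq1$ if the $N_n$ are large enough.
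\end{enumerate}
\end{prop}

\begin{proof}
Open $Q_0$. By Lemma \ref{L:open}(2), its crossing time on the enlarged cells is at most $262$. On $1\leq x\leq2$ set $\rho=1+\beta_0(x-1)g(y)$, where $g\geq0$ is the delay needed for (1) on each cell, cut off in the enlarged cell. By Lemma \ref{L:open}(1), the derivatives of $g$ are bounded independently of $T$ and the $N_n$. Now (1) and (3) hold at level $0$.

Suppose $Q_n$ has been opened, and (1) and (3) hold at level $n$. \emph{Stage $n$} consists of opening $Q_{n+1}$, and then applying Lemma \ref{L:retime} to the reservoirs of $Q_n$. These surgeries, and all later ones, take place inside $Q_n$, on levels in the buffers of $I_n$. So they do not disturb the properties already obtained.

Open $Q_{n+1}$. Let $q$ lie in an enlarged cell of $I_{n+1}$ with type $\tau$ and label $i'$, and let $u$ be its position relative to the cell. For $k\geq1$, let $i$ be the label of cell $k$ of $I_n$. We want stretch $k$ to last $\ell_i+\Delta_k(\tau)$, with $\e_{n+1}(i'+u)$ added for the last stretch. We want stretch $0$ to last $\Delta_0(\tau)$. Let $D_k(q)$ be the desired duration, minus the time that stretch $k$ now spends outside its reservoir. By Lemma \ref{L:rot}, each stretch has a constant number of steps, so $D_k$ is smooth on the enlarged cell.

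\bold{Claim 1:} $\omega_{n+1}|D_k(q)-\Delta_k(\tau)|\leq C\e_{n+1}$.

By (1), \eqref{E:period} and \eqref{E:u}, the run lasts $\ell_i$ to within $3\e_n$. This error, the term $\e_{n+1}(i'+u)$, and the few other passes that start in cells, add up to at most a stage $n$ constant. They are negligible after multiplication by $\omega_{n+1}$.

It remains to bound the passes of level $n$ that start in buffers. There are $O(B_n\zeta_n/w_n+B_n)$ of them. By (3), their time outside $Q_n$, multiplied by $\omega_{n+1}$, is $O(B_{n-1}B_n(\zeta_n+w_n))$.

For their time in $Q_n$, but outside $Q_{n+1}$ and the reservoirs, use the second bound in Lemma \ref{L:open}(3). It applies with $\delta=\zeta_{n+1}/2$, because $q$ is in an enlarged cell and the return map to $I_{n+1}$ moves $q$ by only $w_{n+1}\leq\zeta_{n+1}/4$ in relative position. It gives $O(B_n\zeta_n)+o(1)$. Finally, by Lemma \ref{L:open}(2), the single crossing of $Q_{n+1}$ contributes $O(\kappa_{n+1})$.

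By Assumption 4, all these terms are $O(\e_{n+1})$ when $N_n$ is large.

\bold{Claim 2:} For $l\geq1$ and $\sigma>0$, $\omega_{n+1}^{l+1}|D_k^{(l)}|\leq C_{l,\sigma}w_n^{-\sigma}$, where $C_{l,\sigma}$ is a stage $n$ constant.

Write the present roof function as a sum of three smooth functions. The first is the roof we would have if $Q_n$ were still a box. The second and third are the changes caused by opening $Q_n$ and $Q_{n+1}$.

The derivatives of the first are bounded by stage $n$ constants, by Lemma \ref{L:open}(1) and this claim at earlier stages. It is summed over at most $2/\omega_{n+1}$ steps. The third occurs once, at relative distance at least $\zeta_{n+1}/10$ from the gates of $I_{n+1}$ and from $I_{n+2}$. Both therefore contribute a bounded amount, as does the desired duration.

By Lemma \ref{L:open}(1), the second contributes at most a constant times
$$w_n^{l+1}\sum_j(w_n+d(q_j,G))^{-1-l-\sigma}.$$
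Here the $q_j$ are the visits to $I_n$, and $G$ is the union of $I_{n+1}$ and the gates, both rescaled to $[0,1]$. The $q_j$ are $w_n/2$ separated, so this is at most a stage $n$ constant times $w_n^{-\sigma}$.

\bold{Retiming.} Identify $G_k$ with $I_{n+1}$, and both with $[0,1]$. On each enlarged cell let $g_k$ be
$$\omega_{n+1}D_k/m_k-\zeta_{n+1},$$
multiplied by a fixed cutoff that equals $1$ on the cell. Let $g_k=0$ elsewhere. By Claim 1, \eqref{E:gap} and the definition of $m_k$, we have $g_k\geq0$ and
$$\int g_k=1+O(\e_{n+1}B_n/\e_n),$$
provided $\e_{n+1}$ is small in terms of $\e_n$ and $B_n$. Apply Lemma \ref{L:retime} to the reservoir, with $g=g_k$ and $\zeta=\zeta_{n+1}$. On the cells, its crossing time becomes exactly $D_k$. This gives (2), and gives (1) at level $n+1$.

For (3), consider any pass of level $n+1$, and multiply times by $\omega_{n+1}$. The passes of level $n$ that start in cells contribute $O(1)$, by (1) and \eqref{E:mass}. The reservoirs contribute $O(1)$, by Claim 1 and \eqref{E:gap}. The passes that start in buffers contribute $O(B_n)$ in the rest of $Q_n\setminus Q_{n+1}$, by the first bound in Lemma \ref{L:open}(3). Outside $Q_n$ they contribute $O(\e_{n+1})$, as in Claim 1. Only this last term involves the constant in (3), so one absolute constant works at all levels.

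\bold{Convergence.} The box $Q_n$ has width $2^{-n}$ and height $2^n\kappa_n\leq4^{-n}$. Its reservoirs have width $2^{-n-1}$ and height at least $\e_n/B_n$.

Thus stage $n$ changes $\rho$ by at most $C(n,\e_n,B_n)\e_{n+1}$ in $C^n$. We take $\e_{n+1}$ small enough that this is at most $2^{-n}$. The changes at different stages have disjoint supports, and the first part of (4) follows.

Opening $Q_{n+1}$ changes $H$ by at most a stage $n$ constant times $\omega_{n+1}$ in $C^{n+2}$. By Claim 2, with $\sigma$ small, retiming changes $H$ by at most a stage $n$ constant times $\omega_{n+1}w_n^{-1/2}$. Both bounds tend to zero as $N_n\to\infty$. So does the slope of $H$ on $Q_{n+1}$ before it is opened. Hence $H$ and $\rho$ converge in $C^\infty$, and the second part of (4) holds.

The $Q_n$ shrink to a point, at which $dH=0$. Near any other point only finitely many surgeries occur, so $H_y>0$ there. Finally, each stage depends on $T$ only through finitely many of the choices in Proposition \ref{P:master}, so the limit is Borel in $T$.
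\end{proof}

\bold{The isomorphism.} Let $\Psi$ be the flow we have constructed, with its area normalized to be a probability measure. For almost every point $\xi$, let $q_n\in I_n$ be the start of the pass of level $n$ through $\xi$, and let $v'_n$ be the time since that start. Let $W_n$ be the set where $q_n$ is in a cell and $v'_n<h_n$. On $W_n$, let $\tau'_n$ be the type of the cell.

The complement of $W_n$ has measure $O(\e_n)$. Indeed, $Q_n$ has area $O(\kappa_n)$. By Proposition \ref{P:model}(3), the passes from buffers cover area $O(B_{n-1}B_n\zeta_n)$ outside $Q_n$. The ends of the passes from cells cover area at most $\omega_nA_n$.

On $W_n$, the height $v'_n$ is uniform and independent of $\tau'_n$. By Proposition \ref{P:master}(1), the distribution of $(\tau'_n,v'_n)$ is therefore within $O(\e_n)$ of that of $(\tau_n,v_n)$.

\begin{lem}\label{L:compat}
Outside a set of measure $O(\e_n)$, we have $\xi\in W_n\cap W_{n+1}$, and there are $c,j$ with the following properties. The point $\xi$ lies in pass $j_c+j$. The height $v'_{n+1}$ lies in copy $j$ of block $\iota_{\tau'_{n+1}}(c)$, at distance more than $1$ from its ends. Finally,
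$$\Pi_n(\tau'_{n+1},v'_{n+1})=(\tau'_n,v'_n+r_n),\qquad|r_n|\leq3\e_n.$$
\end{lem}

\begin{proof}
Outside measure $O(\e_n)$, the type $\tau=\tau'_{n+1}$ is typical. Given such a $\tau$, Proposition \ref{P:master}(2) shows that, with probability $1-O(\e_n)$, the height $v'_{n+1}$ lies well inside a copy in a block $\iota_\tau(c)$ whose letter $a$ is such that $a\cdot\tau$ is the type of cell $c$.

Run $c$ starts exactly when this block does. By Proposition \ref{P:model}(1), \eqref{E:period} and \eqref{E:u}, its $j$-th pass starts within $3\e_n$ of the $j$-th copy, and lasts at least $h_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:model}]
By Borel--Cantelli, for almost every $\xi$ the conclusion of Lemma \ref{L:compat} holds for all large $n$. Put $v''_n=v'_n+\sum_{k\geq n}r_k$. The sequence $(\tau'_n,v''_n)$ is compatible with the $\Pi_n$. Call it $\Xi(\xi)$.

Let $F$ be a test function. It is Lipschitz in $v_n$ uniformly in $n$, and $v''_n-v'_n\to0$. Hence
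$$\int F\circ\Xi=\lim_n\int_{W_n}F(\tau'_n,v'_n)=\int F.$$
So $\Xi$ is a measure preserving map to $X\times\bY$.

Fix $t$. For almost every $\xi$ and all large $n$, the points $\xi$ and $\Psi_t\xi$ lie in the same pass of level $n$. They then have the same $\tau'_n$ and $r_n$, and their heights differ by $t$. Thus $\Xi\circ\Psi_t=\Phi^T_t\circ\Xi$.

To see that $\Xi$ is injective, note that for large $n$ the pair $(\tau'_{n+1},v''_{n+1})$ determines $c$ and $j$. So it determines $q_n-q_{n+1}=(j_c+j)\omega_{n+1}$. The $q_n$ converge to the common point of the closures of the $I_n$, so $\Xi(\xi)$ determines $q_n$ for large $n$. It therefore determines, for $m>n$, the flow time $v'_m-v'_n$ from $q_m$ to $q_n$. Since $v''_m-v'_m\to0$, it determines $v'_n$, and hence $\xi$.
\end{proof}

\section{Mixing flows on other surfaces}\label{S:surface}

\begin{proof}[Proof of Theorem \ref{T:main}]
For transformations take $\Gamma=\bZ$. For flows take $\Gamma=\mathbb Q$; by continuity in the weak topology, a map that intertwines rational times intertwines all times.

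Identify our torus with $\bR^2/\bZ^2$ by $(x,y)\mapsto(x/2,y+\alpha x/2)$. Moser's construction \cite{Mos} gives a diffeomorphism, depending continuously on $\rho$, that takes the normalized area to Lebesgue measure. Then translate the fixed point to the origin. By Proposition \ref{P:model}(4), these changes of coordinates and their inverses are bounded in $C^\infty$, independently of $T$ and the $N_n$. Theorems \ref{T:skew} and \ref{T:model} now prove the result for the torus.

Any other $\Sigma$ in the statement is a connected sum of a torus and a closed surface. So it contains a finite graph $\Lambda$ whose complement is diffeomorphic to the torus minus the origin. Two smooth areas of the same finite total mass on a connected, orientable, non-compact surface are related by a diffeomorphism \cite{GS}. Hence we may fix, before choosing any parameters, an identification $\Upsilon$ of the punctured torus with $\Sigma\setminus\Lambda$ that preserves normalized area.

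The box $Q_{n+1}$ lies at a distance from $\partial Q_n$ that is bounded below in terms of Assumptions 1--4. So there are radii $r_n\downarrow0$, depending only on these assumptions, such that the ball of radius $r_n$ about the origin lies in $Q_n$. On the annulus between radii $r_{n+1}$ and $r_n$, the derivatives of $\Upsilon$ and its inverse are bounded.

Choose $\delta_n$ in Proposition \ref{P:model}(4) so small that the image of our vector field has $C^n$ norm at most $2^{-n}$ on the image of this annulus, for all $T$. Then all its derivatives tend to zero at $\Lambda$, so it extends by zero to a smooth vector field on $\Sigma$. The resulting flow preserves area, is Borel in $T$, and is isomorphic to $\Phi^T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Theorem \ref{T:main} gives one reduction. A fixed measure space isomorphism of $\Sigma$ with $[0,1]$ gives the other, and shows that the relation is analytic. Isomorphism of ergodic transformations is complete analytic \cite{FRW} and is not classifiable by countable structures \cite{Hjo,FW1}. Both properties pass to our flows by the version of Theorem \ref{T:main} for transformations.
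\end{proof}

\end{document}
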